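\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title[Random groups are measure equivalence superrigid]{Random groups at density $1/4<d<1/2$ are measure equivalence superrigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a random group $G$ in the Gromov density model at $1/4<d<1/2$, we show that every $G$-valued cocycle over an ergodic probability measure preserving action of $G$ is cohomologous to the trivial or the identity homomorphism. The known actions on CAT(0) cube complexes show that this fails at every density $d<1/4$. We deduce that any countable group measure equivalent to $G$ is, modulo a finite kernel, a finite index subgroup of $G$, and that every free weakly mixing action of $G$ is W$^*$-superrigid.
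\end{abstract}

\maketitle

\section{Introduction}
Random presentations give a precise meaning to the question \emph{How rigid is a typical group?} We work in the following model.

\begin{defn}
Fix a set $S$ of $n\geq 2$ generators and a \emph{density} $d\in(0,1)$. A \emph{random group} is $G=\langle S\mid R\rangle$, where $R$ is a list of $\lfloor(2n-1)^{d\ell}\rfloor$ independent, uniformly distributed, cyclically reduced words of length $\ell$. A statement holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $\ell\to\infty$.
\end{defn}

The following hold w.o.p.
\begin{itemize}
\item For $d<1/2$, the group $G$ is torsion-free and non-elementary hyperbolic \cite{Gro,Oll05}.
\item For $d<1/6$, it acts freely and cocompactly on a CAT(0) cube complex \cite{OW}.
\item For $d<1/4$, it acts with unbounded orbits on a CAT(0) cube complex. This is due to Ashcroft \cite{Ash}, after wall constructions of Ollivier-Wise \cite{OW}, Mackay-Przytycki \cite{MP} and Montee \cite{Mon} at densities below $1/5$, $5/24$ and $3/14$.
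\item For $d>1/4$, it has Property (T). This is due to Oppenheim \cite{Opp}; the range $d>1/3$ goes back to \cite{Zuk,KK}.
\end{itemize}

Thus walls disappear at density $1/4$. One would like to know what replaces them. For lattices in higher rank Lie groups, Property (T) comes with much stronger theorems, which classify cocycles and recover the ambient group from the orbits of an action. We show that random groups satisfy theorems of this kind as soon as $d>1/4$, and that what is recovered is the group $G$ itself.

All measure spaces will be standard, and p.m.p.\ stands for probability measure preserving. A \emph{cocycle} over a p.m.p.\ action of $G$ on $\Omega$ is a measurable map $c\colon G\times\Omega\to G$ with $c(gh,\omega)=c(g,h\omega)c(h,\omega)$.

\begin{thm}\label{thm:cocycle}
At density $1/4<d<1/2$, a random group $G$ w.o.p.\ has the following property. For every p.m.p.\ action of $G$ on a space $\Omega$ and every cocycle $c\colon G\times\Omega\to G$, there are an invariant partition $\Omega=\Omega_0\sqcup\Omega_1$ and a measurable map $\varphi\colon\Omega\to G$ such that, almost everywhere,
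\[
c(g,\omega)=\varphi(g\omega)\varphi(\omega)^{-1}\ \text{ on }\Omega_0,\qquad
c(g,\omega)=\varphi(g\omega)\,g\,\varphi(\omega)^{-1}\ \text{ on }\Omega_1 .
\]
\end{thm}

There is no integrability assumption on $c$ and no assumption on the action. The bound $1/4$ is sharp: at every $d<1/4$, walls produce cocycles which are not of this form (Proposition \ref{prop:sharp}).

Countable groups $G$ and $H$ are \emph{measure equivalent} \cite{Gro} if they have a \emph{coupling}. This is a non-null $\sigma$-finite measure space with commuting, free, measure preserving actions of $G$ and $H$, each having a fundamental domain of finite measure. For example, lattices in the same locally compact second countable group are measure equivalent.

\begin{thm}\label{thm:ME}
At density $1/4<d<1/2$, a random group $G$ is w.o.p.\ measure equivalence superrigid. More precisely, every countable group $H$ measure equivalent to $G$ admits a homomorphism $H\to G$ with finite kernel and finite index image.
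\end{thm}

\begin{cor}\label{cor:main}
At density $1/4<d<1/2$, the following hold w.o.p.
\begin{enumerate}
\item If a free ergodic p.m.p.\ action of $G$ is stably orbit equivalent to a free ergodic p.m.p.\ action of any countable group, then the two actions are virtually conjugate.
\item Every free weakly mixing p.m.p.\ action of $G$ on a space $\Omega$ is W$^*$-superrigid. That is, any free ergodic p.m.p.\ action of a countable group whose crossed product is isomorphic to $L^\infty(\Omega)\rtimes G$ is conjugate to it.
\item For fixed $0<d'<d$, the group $G$ is not measure equivalent to a random group at density $d'$ with the same $n$ and $\ell$.
\end{enumerate}
\end{cor}

Measure equivalence rigidity began with Furman's theorem on higher rank lattices \cite{Fur1}. Superrigidity is known for most mapping class groups \cite{Kid}, for $\mathrm{Out}(F_N)$ with $N\geq3$ \cite{GH}, and for Higman groups on at least five generators \cite{HH}, among others. These proofs rely on patterns of commuting or normalizing subgroups, which a hyperbolic group does not have. For lattices in real hyperbolic spaces of dimension at least three, Bader-Furman-Sauer \cite{BFS} prove rigidity under an integrability hypothesis. As far as we know, Theorem \ref{thm:ME} gives the first infinite hyperbolic groups which are measure equivalence superrigid. We do not know whether it remains true for $d\leq 1/4$.

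Here is the idea of the proof. A cocycle is the same as a stationary random map $f\colon G\to G$. Cut each relator into four sides, so that a $2$-cell becomes a quadrilateral $g_1g_2g_3g_4$. We first modify $f$ so that most sides have images of length $O(\ell)$. We then attach to each vertex $g$ a small set $Z(g)$, through which a geodesic from $f(gu)$ to $f(gv)$ must pass for most \emph{independent} sides $u,v$.

Suppose the same held when $u,v$ are adjacent sides of a relator. Then a geodesic from $f(g_1)$ to $f(g_3)$ would pass through both $Z(g_2)$ and $Z(g_4)$, and a spectral gap would force the cocycle to be trivial. This cannot always happen, because the identity map exists. The key point is that it can fail in essentially one way only: the geodesic takes a shortcut across a $2$-cell labelled by the very relator under consideration. In that case $f$ is correlated with a translation, and the spectral gap turns the correlation into an exact equality.

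Several ingredients have precedents. Our spectral gap (Proposition \ref{prop:gap}) is a quantitative form of Oppenheim's theorem; we include a proof because we need an exponentially small bound. Section \ref{sec:short} combines Gromov's tree approximation with the principle, due to Adams-Spatzier \cite{AS}, that cocycles of Kazhdan groups into trees are bounded. The weight function of Section \ref{sec:hulls} is a predimension in the sense of Hrushovski \cite{Hru}, and the counting in Section \ref{sec:ladders} is modelled on that of Shelah-Spencer \cite{SS}. The passage from Theorem \ref{thm:cocycle} to Theorem \ref{thm:ME} is the method of Furman \cite{Fur1}, as developed in \cite{MS,Kid,BFS}.

\subsection{Organization}
Section \ref{sec:background} recalls the isoperimetric inequality and proves a counting lemma. Section \ref{sec:mixing} proves the spectral gap. Section \ref{sec:short} shortens cocycles, and Section \ref{sec:hulls} builds the convex subgraphs from which the sets $Z(g)$ are obtained. Section \ref{sec:ladders} describes the shortcuts. Section \ref{sec:rigidity} proves the results stated above.

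\section{Background and Definitions}\label{sec:background}

Fix $n\geq2$ and $1/4<d<1/2$, and put
\[
q=2n-1,\quad M=\lfloor q^{d\ell}\rfloor,\quad \kappa=\tfrac12-d,\quad \beta=\tfrac15\left(d-\tfrac14\right),\quad \lambda=q^{-\beta\ell}.
\]
Implied constants depend only on $n$ and $d$, unless a subscript says otherwise. We always take $\ell$ large in terms of all constants.

Let $X$ be the Cayley complex of $G$. We write $|x,y|$ for distance in $X^{(1)}$, and $|x,y|_Y$ for distance in a subgraph $Y$. The length of a word or path $W$ is $|W|$, and the number of faces of a diagram $D$ is $|D|$. The Gromov product is $(x|y)_o=\frac12(|o,x|+|o,y|-|x,y|)$. Let $\W_t$ be the set of reduced words of length $t$, and let $\sigma_t$ be the uniform probability measure on it.

\begin{thm}[\cite{Gro,Oll05,Oll07}]\label{thm:IPI}
W.o.p.\ $G$ is torsion-free and non-elementary hyperbolic, $X$ is contractible, and every reduced van Kampen diagram satisfies $|\partial D|\geq\kappa\ell|D|$. Moreover there is $1\leq\delta=O(\ell)$ such that
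\[
(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta\qquad\text{for all }o,x,y,z\in G.
\]
\end{thm}

We assume these conclusions from now on. In particular $X^{(1)}$ has girth at least $\kappa\ell$, so a reduced path of length less than $\kappa\ell/2$ is determined by its endpoints. Also, every non-trivial conjugacy class of $G$ is infinite.

\subsection{Patterns}

\begin{defn}
A \emph{pattern of complexity $K$} consists of at most $K$ linearly ordered \emph{slots}, each to be filled by a cyclically reduced word of length $\ell$, and at most $K$ \emph{conditions}. A condition either prescribes the subword in a cyclic interval of a slot, or requires the subwords in two cyclic intervals to be equal, or requires them to be mutually inverse.

Order the positions first by slot and then from left to right. A position is \emph{forced} if some condition prescribes its letter or ties it to a strictly earlier position. Let $b_i$ be the number of forced positions in slot $i$.
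\end{defn}

There are at least $\frac89q^\ell$ cyclically reduced words of length $\ell$. Filling in the positions in order, we see that independent random words satisfy a pattern of complexity $K$ with probability at most
\begin{equation}\label{eq:pattern}
2^Kq^{-\sum b_i}.
\end{equation}

Let $R'$ be a second random list, independent of $R$, at a fixed density $d'\in(0,1)$. Assign each slot $i$ to one of the two lists, and let $d_i\in\{d,d'\}$ be the density of that list. A \emph{solution} fills the slots with distinct entries of the assigned lists so that the conditions hold.

\begin{lemma}\label{lem:pattern}
For all $K$ and $\eps>0$ there is $N$ such that the following holds w.o.p. Suppose that a pattern of complexity $K$ has $N$ solutions, no two using a common entry, or that it has one solution and prescribes no subwords. Then, for all weights $m_1\geq m_2\geq\dots\geq0$,
\[
\sum m_ib_i\leq\ell\sum m_id_i+\eps\ell m_1 .
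\]
\end{lemma}

\begin{proof}
Consider patterns with $\sum b_i>\ell\sum d_i+\eps\ell$. By \eqref{eq:pattern}, the expected number of $N$-tuples of disjoint solutions of such a pattern is at most $(2^Kq^{-\eps\ell})^N$. There are at most $\ell^{O_K(1)}(2n)^{K\ell}$ patterns, and only $\ell^{O_K(1)}$ of them prescribe no subwords. So, for large $N$, w.o.p.\ none of them satisfies the hypothesis. Applying this to the first $k$ slots of the given pattern yields $\sum_{i\leq k}b_i\leq\ell\sum_{i\leq k}d_i+\eps\ell$. Multiply by $m_k-m_{k+1}$, with $m_{k+1}=0$ for the last slot, and sum over $k$.
\end{proof}

The next statement is a form of Odrzyg\'o\'zd\'z's non-planar isoperimetric inequality \cite{Odr}. For a set $\F$ of $2$-cells of $X$, let $E(\F)$ be the set of edges in their boundaries.

\begin{cor}\label{cor:sparse}
For each $K$, w.o.p.\ every set $\F$ of at most $K$ $2$-cells of $X$ satisfies $|E(\F)|\geq(\frac12+\frac34\kappa)\ell|\F|$.
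\end{cor}

\begin{proof}
Take one slot for each relator labelling a cell of $\F$, ordered by decreasing multiplicity $m_i$. Cut the boundaries of the cells into $O_K(1)$ paths shorter than $\kappa\ell/2$. Two such paths have connected intersection, so the overlaps in $\F$ define a pattern of bounded complexity. A cell is determined by its relator and the edge at a given position. Hence the incidences of cells with a given edge have distinct positions, and all but the earliest are forced. By Lemma \ref{lem:pattern} with $\eps=\kappa/4$,
\[
\ell|\F|-|E(\F)|\leq\sum m_ib_i\leq(d+\kappa/4)\ell|\F|. \qedhere
\]
\end{proof}

\subsection{Cocycles as Random Maps}
Given a cocycle $c$, put $f_\omega(g)=c(g^{-1},\omega)^{-1}$. The cocycle identity becomes
\[
f_\omega(gh)=f_\omega(g)f_{g^{-1}\omega}(h),
\]
and from now on we call $f$ the cocycle. The distribution of $|f_\omega(g),f_\omega(g')|$ depends only on $g^{-1}g'$. The cocycles \emph{cohomologous} to $f$ are those of the form
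\begin{equation}\label{eq:cohom}
f'_\omega(g)=\varphi(\omega)^{-1}f_\omega(g)\varphi(g^{-1}\omega)
\end{equation}
with $\varphi\colon\Omega\to G$ measurable. Theorem \ref{thm:cocycle} says that we can achieve $f'_\omega(g)=1$ on $\Omega_0$ and $f'_\omega(g)=g$ on $\Omega_1$.

\section{Mixing at Corners}\label{sec:mixing}

Fix a position in $\Z/\ell\Z$ and lengths $a,b\in[\ell/5,(\frac14+\beta)\ell]$. In each relator, write the $a$ letters before this position as $u^{-1}$ and the $b$ letters after it as $v$. Let $\nu$ be the distribution of $(u,v)$ for a uniformly chosen entry of $R$. Let $\nu_0$ be the uniform distribution on the pairs in $\W_a\times\W_b$ with $u^{-1}v$ reduced. Note that $\nu_0\leq2\,\sigma_a\times\sigma_b$.

\begin{lemma}\label{lem:mixing}
W.o.p., for every choice of position and lengths, the marginals of $\nu$ agree with $\sigma_a$ and $\sigma_b$ up to a factor $1\pm\lambda$, and
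\[
\big|\E_\nu\langle F_1(u),F_2(v)\rangle-\E_{\nu_0}\langle F_1(u),F_2(v)\rangle\big|\leq\lambda\,\|F_1\|_{L^2(\sigma_a)}\|F_2\|_{L^2(\sigma_b)}
\]
for all functions $F_1,F_2$ with values in a Hilbert space.
\end{lemma}

\begin{proof}
The non-backtracking Markov chain on $S^{\pm1}$ has non-trivial eigenvalues $\pm1/q$. So the law of $(u,v)$ for a random cyclically reduced word agrees with $\nu_0$ up to a factor $1+O(q^{-(\ell-a-b)})=1+o(\lambda)$.

Let $N=\max\{|\W_a|,|\W_b|\}$, so that $M\lambda^2/N\geq\frac14q^{2\beta\ell}$. Chernoff's inequality gives the statement on marginals. To each relator attach the $\W_a\times\W_b$ matrix whose only non-zero entry is $(|\W_a||\W_b|)^{1/2}$, in place $(u,v)$. These $M$ matrices are independent, and their norms and second moment matrices are $O(N)$. By the matrix Bernstein inequality \cite{Tro}, their average is within $\lambda/2$ of its mean in operator norm, except with probability $2N\exp(-c'M\lambda^2/N)$ for some constant $c'>0$. This is the required estimate for scalar functions. Sum over coordinates, and take a union bound over the $O(\ell^3)$ choices.
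\end{proof}

We assume this conclusion from now on. If $|t-\ell/2|\leq\beta\ell$, it applies to the two halves of the prefix of length $t$ of a relator, and to the two halves of the remaining suffix. The prefix and the suffix are mutually inverse in $G$, which lets us compare $\sigma_t$ with $\sigma_{\ell-t}$.

For a unitary representation $\pi$, write $\pi(\sigma_t)=\E_{w\sim\sigma_t}\pi(w)$. Let $V_+$ and $V_-$ be the subspaces on which every generator acts by $1$ and by $-1$, respectively.

\begin{prop}\label{prop:gap}
Let $\alpha=\beta/12$. For every unitary representation $\pi$ of $G$ and every $j\geq\ell/5$, the operator $\pi(\sigma_j)$ has norm at most $q^{-\alpha\ell}$ on $(V_+\oplus V_-)^\perp$.
\end{prop}

\begin{proof}
Let $T=\pi(\sigma_1)$. Its eigenspaces for $\pm1$ are $V_\pm$. We have $\pi(\sigma_j)=p_j(T)$, where $p_0=1$, $p_1=x$ and $qp_{j+1}=(q+1)xp_j-p_{j-1}$.

Put $t=\lceil(\frac12-\beta)\ell\rceil$ and $t'=\ell-t$, so that $t'-t\geq\beta\ell$. For a unit vector $\xi$ let
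\[
E_j=\E_{w\sim\sigma_j}\|\pi(w)\xi-\xi\|^2=2-2\langle p_j(T)\xi,\xi\rangle .
\]
By the triangle inequality, $E_j\leq j^2E_1$. With $F(u)=\pi(u)\xi-\xi$ we have $\|\pi(u^{-1}v)\xi-\xi\|^2=\|F(u)-F(v)\|^2$. Expand the square and apply Lemma \ref{lem:mixing}. This shows that the mean of $\|\pi(w)\xi-\xi\|^2$ over the prefixes $w$ of length $t$ of the relators is $E_t+O(\lambda\ell^2E_1)$. The mean over the complementary suffixes is $E_{t'}+O(\lambda\ell^2E_1)$, and the two means are equal. Taking approximate eigenvectors, we get
\begin{equation}\label{eq:spec}
|p_t(x)-p_{t'}(x)|=O\big(\lambda\ell^2(1-x)\big)\qquad\text{for $x$ in the spectrum of }T.
\end{equation}

Let $x=(qz+z^{-1})/(q+1)$ with $q^{-\beta/2}\leq z\leq1$, so that $z\leq x\leq1$. Solving the recurrence gives
\[
p_j(x)=z^j+\frac{q(1-z^2)}{(q+1)(qz^2-1)}\big(z^j-(qz)^{-j}\big),
\]
and hence $z^j\leq p_j(x)\leq z^j(1+O(1-z))$. Therefore
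\[
p_t(x)-p_{t'}(x)\geq(t'-t-O(1))(1-z)z^{t'}\geq\lambda^{1/2}(1-x).
\]
By \eqref{eq:spec}, $x$ is not in the spectrum unless $x=1$. The same is true of $-x$. If $\ell$ is even, this follows by twisting $\pi$ by the character sending each generator to $-1$. If $\ell$ is odd, then $p_t(-x)$ and $p_{t'}(-x)$ have opposite signs and moduli at least $\lambda^{1/2}$, contrary to \eqref{eq:spec}.

So at every point $x\neq\pm1$ of the spectrum, both characteristic roots of the recurrence have modulus at most $q^{-\beta/2}$. Thus $|p_j(x)|=O(jq^{-\beta j/2})$, which is at most $q^{-\alpha\ell}$ for $j\geq\ell/5$.
\end{proof}

\section{Shortening Cocycles}\label{sec:short}

A measurable cocycle can stretch distances by an arbitrary amount. In this section we remove the stretching.

\begin{prop}\label{prop:short}
For every $\eps>0$ there is $C$ such that w.o.p.\ every cocycle over an ergodic p.m.p.\ action of $G$ is cohomologous to a cocycle $f$ with the following property. For each $t\leq\ell$, if $\omega\in\Omega$ and $u\sim\sigma_t$ are chosen independently, then $|1,f_\omega(u)|\leq C\ell$ with probability at least $1-\eps$.
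\end{prop}

\subsection{Approximation by Trees}
We use the kernel $Q_L(x,y)=e^{-|x,y|/L}$, extended bilinearly to measures. On a tree it would be positive definite. We first show that for $L\gg\ell$ it nearly is.

Fix $o\in G$ and \emph{landmarks} $s_1,\dots,s_m\in G$. Take Gromov products at $o$, and put $\tau(x)=\max_j(x|s_j)$. Let $\Lambda=2\lceil1/\beta\rceil+2$. Call a pair $(x,y)$ \emph{ordinary} if
\[
(x|y)\leq\min\{\tau(x),\tau(y)\}+\Lambda\delta .
\]

\begin{lemma}\label{lem:tree}
There are vectors $\xi(x)$ of norm at most $1$ in a Hilbert space such that $\langle\xi(o),\xi(y)\rangle=Q_L(o,y)$ for all $y$, and
\[
|\langle\xi(x),\xi(y)\rangle-Q_L(x,y)|\leq2(m+\Lambda+2)\delta/L
\]
for all ordinary pairs. Given a probability measure $\mu$ on $G$, the landmarks can be chosen so that $(\mu\times\mu)\{(x|y)>\tau(x)\}\leq1/m$.
\end{lemma}

\begin{proof}
For landmarks $s,s'$, let $[s,s']$ be the maximum, over chains of landmarks from $s$ to $s'$, of the least Gromov product of consecutive terms, with $[s,s]=\infty$. Let $s(x)$ be a landmark realizing $\tau(x)$, and put
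\[
(x|y)'=\min\{\tau(x),\tau(y),[s(x),s(y)]\}.
\]
For each $h$, the relation $(x|y)'\geq h$ is symmetric and transitive, so its indicator is a positive definite kernel. Integrating over $h$, we see that $e^{2(x|y)'/L}$ is positive definite. Hence there are vectors with
\[
\langle\xi(x),\xi(y)\rangle=\exp\big(-(|o,x|+|o,y|-2(x|y)')/L\big).
\]
As $0\leq\tau(x)\leq|o,x|$, they have norm at most $1$ and the right products with $\xi(o)$. Hyperbolicity gives $(x|y)\geq(x|y)'-m\delta$ for all pairs. It also gives $(s(x)|s(y))\geq\min\{\tau(x),(x|y),\tau(y)\}-2\delta$, so $(x|y)'\geq(x|y)-(\Lambda+2)\delta$ for ordinary pairs. This proves the estimate.

Finally, choose $x,y,s_1,\dots,s_m$ independently with law $\mu$. By symmetry, $(x|y)$ exceeds all of the $(x|s_j)$ with probability at most $1/(m+1)$.
\end{proof}

\begin{lemma}\label{lem:kernel}
For every $\eps>0$ there is $L_0$ such that the following hold for all $L\geq L_0\ell$.
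\begin{enumerate}
\item For all finitely supported probability measures $\mu,\mu'$ on $G$ and all $z\in G$,
\[
Q_L(z,\mu-\mu')^2\leq Q_L(\mu-\mu',\mu-\mu')+O(\eps).
\]
\item For $\nu,\nu_0$ as in Lemma \ref{lem:mixing} and all maps $x\colon\W_a\to G$ and $y\colon\W_b\to G$,
\[
\E_\nu Q_L(x(u),y(v))=\E_{\nu_0}Q_L(x(u),y(v))+O(\eps).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m\geq64/\eps^2$, and take $L_0$ so large that the error in Lemma \ref{lem:tree} is at most $\eps$. For (1), take $o=z$, choose landmarks for $\frac12(\mu+\mu')$, and apply the Cauchy-Schwarz inequality to $\xi(o)$ and $\int\xi\,d(\mu-\mu')$.

For (2), give the disjoint union $I=\W_a\sqcup\W_b$ the measure $\mu=\frac12(\sigma_a+\sigma_b)$. We pull back Gromov products to $I$ by the two maps, and choose landmarks for the image of $\mu$. By Lemma \ref{lem:mixing} applied to the vectors $\xi$, it suffices to show that the non-ordinary pairs have measure $O(\eps)$ for both $\nu_0$ and $\nu$. For $\nu_0$ this follows from the choice of landmarks.

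Call $i\in I$ \emph{good} if $\mu\{i':(i|i')>\tau(i)\}\leq\eps/64$. The other points have $\mu$-measure at most $\eps$. Form the bipartite graph whose edges are the non-ordinary pairs with both endpoints good, and suppose for a contradiction that its edge set has $\nu$-measure at least $\eps$.

Repeatedly delete any vertex whose remaining edges have measure less than $\eps/4$ times its own $\sigma_a$- or $\sigma_b$-measure. This removes measure at most $\eps/2$, so a non-empty subgraph is left. Let a set of vertices on one side of this subgraph have measure $p$, and let its set of neighbours have measure $p'$. Lemma \ref{lem:mixing} gives
\[
\eps p/4\leq2pp'+\lambda\sqrt{pp'},
\]
so either $p'\geq\eps/16$ or $p'\geq p/\lambda$. Starting from one vertex $i$, the second alternative cannot hold $\Lambda/2$ times in a row. So the vertices joined to $i$ by paths of between $1$ and $\Lambda/2$ edges have $\mu$-measure at least $\eps/32$.

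On the other hand, consider an edge $(i_1,i_2)$ with $\tau(i_1)\leq\tau(i_2)$. We have $\tau(i_1)\geq\min\{(i_1|i_2),\tau(i_2)\}-\delta$ and $(i_1|i_2)>\tau(i_1)+\delta$, so $\tau(i_1)\geq\tau(i_2)-\delta$. Hence every edge of one of our paths has Gromov product greater than $\tau(i)+\Lambda\delta/2$. By hyperbolicity, its endpoint $i'$ satisfies $(i|i')>\tau(i)$. This contradicts the goodness of $i$.
\end{proof}

\subsection{Recentring}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Let $\eps$ be small, put $\eta=\eps^{1/8}$, and take $L_0$ from Lemma \ref{lem:kernel}, enlarged so that $4\delta+2\leq\eta L_0\ell$. Let $\mu=\frac12(\sigma_\ell+\sigma_{\ell+1})$. Convolutions are taken in the free group. Given $f$ and $L$, put $\phi(g)=\int Q_L(1,f_\omega(g))\,d\omega$ and extend $\phi$ linearly to measures. Say that $f$ \emph{has scale $L$} if $\phi(\mu*\mu)\geq0.9$.

\begin{claim}\label{claim:descent}
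If $f$ has scale $L\geq L_0\ell$, then there is a cohomologous cocycle $f'$ such that, for each $t\leq2\ell+2$ and $g\sim\sigma_t$, we have $|1,f'_\omega(g)|\leq3\eta L$ with probability $1-O(\eta)$.
\end{claim}

For small $\eps$, the cocycle $f'$ then has scale $L/2$. Any given cocycle has scale $2^jL_0\ell$ for some $j$. Applying the claim $j+1$ times proves the proposition, with $C=L_0$ and with $O(\eta)$ in place of $\eps$. We prove the claim in three steps.

\textbf{Step 1.} \emph{For $t\leq2\ell+2$ we have $\phi(\mu*\sigma_t*\mu)=\phi(\mu*\mu)+O(\eps)$.}

For any word $w$ we have $\phi(wu^{-1}v)=\int Q_L(f_\omega(uw^{-1}),f_\omega(v))\,d\omega$. Apply Lemma \ref{lem:kernel}(2) to the prefixes and to the inverted suffixes of the relators, and average over $w\sim\sigma_b$. This gives
\begin{equation}\label{eq:swap}
\phi(\sigma_b*\sigma_t)=\phi(\sigma_b*\sigma_{\ell-t})+O(\eps)\qquad\text{if }|t-\ell/2|\leq\beta\ell .
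\end{equation}
In a product of independent words of $\W_b$ and $\W_t$, at least $i$ pairs of letters cancel with probability $(q+1)^{-1}q^{1-i}$, for $1\leq i\leq\min\{b,t\}$. Given its length, the product is uniformly distributed. So there is a function $\psi$ with $\phi(\sigma_b*\sigma_t)=\psi(b+t)+o(1)$ for all $b,t\geq\ell/5$.

By \eqref{eq:swap}, $\psi(s+j)=\psi(s)+O(\eps)$ whenever $s\geq\ell$, $0\leq j\leq2\beta\ell$ and $j\equiv\ell\pmod2$. After boundedly many such moves, we see that $\psi$ is constant up to $O(\eps)$ on each parity class in $[\ell,6\ell]$. The measure $\mu*\sigma_t$ is a convex combination of the $\sigma_b$, with all but $o(1)$ of its mass on $b\in[\ell/2,4\ell]$. Since $\mu$ weights the two parities equally,
\[
\phi(\mu*\sigma_t*\mu)=\tfrac12\big(\psi(2\ell)+\psi(2\ell+1)\big)+O(\eps).
\]
This holds in particular for $t=0$, which completes Step 1.

\textbf{Step 2.} \emph{Smoothing $f$ gives an almost invariant function.}

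Define $\Phi_\omega^g(z)=\E_{w\sim\mu}Q_L(z,f_\omega(gw))$ for $z\in G$. By Step 1 and Lemma \ref{lem:kernel}(1),
\begin{equation}\label{eq:Phi}
\E_{g\sim\sigma_t}\int\|\Phi_\omega^1-\Phi_\omega^g\|_\infty^2\,d\omega=O(\eps)\qquad(t\leq2\ell+2).
\end{equation}
Let $h(\omega)=\max_z\Phi^1_\omega(z)$. Then $\int h\geq\phi(\mu*\mu)\geq0.9$, and $\max_z\Phi_\omega^g(z)=h(g^{-1}\omega)$. On the functions of mean zero in $L^2(\Omega)$, averaging over $\mu$ has norm at most $q^{-\alpha\ell}$. Indeed, $V_+=0$ by ergodicity, $\mu$ annihilates $V_-$, and Proposition \ref{prop:gap} applies to the rest. So \eqref{eq:Phi} shows that $h$ has variance $O(\eps)$. In particular $h\geq0.8$ with probability $1-O(\eps)$.

\textbf{Step 3.} \emph{We take the centre of a level set.}

For $\theta\in[0.6,0.8]$ let $B_\omega(\theta)=\{z:\Phi_\omega^1(z)\geq\theta\}$. Since $\Phi_\omega^1(z)+\Phi_\omega^1(z')\leq1+e^{-|z,z'|/2L}$, this set has diameter at most $4L$. Let $\varrho_\omega(\theta)$ be the least radius of a ball about a vertex containing it, taken to be $0$ if it is empty. This is non-increasing in $\theta$. So we can fix $\theta$, with $\theta^\pm=\theta\pm\eta^2$ in $[0.6,0.8]$, such that
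\[
\int\big(\varrho_\omega(\theta^-)-\varrho_\omega(\theta^+)\big)\,d\omega=O(\eta^2L).
\]
Let $\varphi(\omega)$ be the centre of a smallest ball containing $B_\omega(\theta)$, and define $f'$ by \eqref{eq:cohom}. Then $|1,f'_\omega(g)|=|z,z'|$, where $z=\varphi(\omega)$, and $z'=f_\omega(g)\varphi(g^{-1}\omega)$ is the centre of a smallest ball containing $\{\Phi_\omega^g\geq\theta\}$.

With probability $1-O(\eta)$ we have
\[
h(\omega)\geq0.8,\qquad\|\Phi_\omega^1-\Phi_\omega^g\|_\infty\leq\eta^2,\qquad\varrho_\omega(\theta^-)-\varrho_\omega(\theta^+)\leq\eta L.
\]
Both level sets then lie between the non-empty set $B_\omega(\theta^+)$ and $B_\omega(\theta^-)$. So every point of $B_\omega(\theta^+)$ is within $\varrho_\omega(\theta^-)$ of both $z$ and $z'$. By hyperbolicity, it is within $\varrho_\omega(\theta^-)-\frac12|z,z'|+2\delta+1$ of a middle vertex of a geodesic from $z$ to $z'$. This number is therefore at least $\varrho_\omega(\theta^+)$, and so $|z,z'|\leq2\eta L+4\delta+2\leq3\eta L$.
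\end{proof}

\section{Building Hulls}\label{sec:hulls}

In a tree, the union of two geodesics from a common point is convex. We now find a substitute for this at the scale $\ell$, where hyperbolicity gives no information.

\begin{defn}
A connected subgraph $Y\subset X^{(1)}$ is \emph{strongly convex} if, for all vertices $p,p'$ of $Y$, every reduced path in $X$ from $p$ to $p'$ of length less than $|p,p'|_Y+\kappa\ell/2$ lies in $Y$.
\end{defn}

\begin{prop}\label{prop:hulls}
For all $C,\eta>0$ there is $C'$ such that the following holds w.o.p. Let $\mu$ be a probability measure on the ball of radius $C\ell$ about $1$. Then each vertex $x$ of this ball has a strongly convex \emph{hull} $Y(x)$, containing $1$ and $x$ and having at most $C'\ell$ edges, such that $Y(x)\cup Y(y)$ is strongly convex with $(\mu\times\mu)$-probability at least $1-\eta$.
\end{prop}

\begin{proof}
Put $m=\lceil4C/(\kappa\eta)\rceil$ and $C'=4mC/\kappa$. Call a finite subcomplex of $X$ \emph{small} if it has at most $2C'+(4C'+1)/\kappa$ $2$-cells. Define its \emph{weight} by
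\[
w(Y)=\#\{\text{edges of }Y\}-\tfrac12(1+\kappa)\ell\cdot\#\{\text{$2$-cells of }Y\}.
\]
By Corollary \ref{cor:sparse}, a small subcomplex has at most $4w(Y)/\kappa$ edges and at most $4w(Y)/(\kappa\ell)$ $2$-cells. In particular its weight is non-negative.

\begin{claim}\label{claim:convex}
Let $Y$ be a connected subcomplex with at most $2C'\ell$ edges and $2C'$ $2$-cells. If $w(Y')\geq w(Y)-\kappa\ell/4$ for every small $Y'\supset Y$, then $Y^{(1)}$ is strongly convex.
\end{claim}

\begin{proof}
Let $W$ be an embedded path in $X$ between vertices $p,p'$ of $Y$, not contained in $Y$, with $|W|\leq|p,p'|_Y+\ell$. We use chains with coefficients in $\Z/2\Z$. Close up $W$ by a shortest path in $Y$, and fill the resulting loop using Theorem \ref{thm:IPI}. Discard the cells which lie in $Y$. We obtain a set $\F$ of at most $(4C'+1)/\kappa$ cells, none in $Y$, with
\[
\partial\F=(W\setminus Y)+W_1,
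\]
where $W_1$ is a set of edges of $Y$. The set $\F$ is non-empty, so the hypothesis gives
\[
|E(\F)\setminus Y|\geq\tfrac12(1+\kappa)\ell|\F|-\kappa\ell/4 .
\]
Edges of $E(\F)$ outside $Y\cup W$ are covered at least twice by the cells of $\F$. Therefore
\[
\ell|\F|\geq|W_1|+2|E(\F)\setminus Y|-|W\setminus Y|,
\]
and so $|W\setminus Y|\geq|W_1|+\kappa\ell/2$. The chain $W_1+(W\cap Y)$ lies in $Y$ and has boundary $p+p'$, so it has at least $|p,p'|_Y$ edges. Thus $|W|\geq|p,p'|_Y+\kappa\ell/2$.

It follows that every path in $X$ from $p$ to $p'$ has length at least $|p,p'|_Y$. A reduced path which is not embedded can be shortened by at least $\kappa\ell$ by deleting a loop. So it has length at least $|p,p'|_Y+\kappa\ell$.
\end{proof}

For a finite connected subgraph $A\ni1$, let $\rho(A)$ be the least weight of a small subcomplex containing $A$. It is monotone in $A$, and is realized by a connected subcomplex. Choose a geodesic $A_x$ from $1$ to each $x$. Let $h_j$ be the expectation of $\rho(\{1\}\cup A_{x_1}\cup\dots\cup A_{x_j})$ for independent $x_i\sim\mu$. Then
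\[
\sum_{j=0}^{m-1}(2h_{j+1}-h_{j+2}-h_j)\leq h_1-h_0\leq C\ell .
\]
So there is a union $A$ of $\{1\}$ and fewer than $m$ of the geodesics such that
\[
\iota(x,y)=\rho(A\cup A_x)+\rho(A\cup A_y)-\rho(A\cup A_x\cup A_y)-\rho(A)
\]
has $(\mu\times\mu)$-mean at most $C\ell/m$.

Let $Y_x$ be a connected subcomplex realizing $\rho(A\cup A_x)\leq mC\ell$. It has at most $C'\ell$ edges and $C'$ $2$-cells. Since $w(Y_x\cap Y_y)\geq\rho(A)$, we have
\[
w(Y_x\cup Y_y)=w(Y_x)+w(Y_y)-w(Y_x\cap Y_y)\leq\rho(A\cup A_x\cup A_y)+\iota(x,y).
\]
In particular $\iota\geq0$. By Markov's inequality, $\iota(x,y)\leq\kappa\ell/4$ with probability at least $1-\eta$. Claim \ref{claim:convex} applies to $Y_x\cup Y_y$ for these pairs, and to $Y_x$ for every $x$. Take $Y(x)=Y_x^{(1)}$.
\end{proof}

\section{Shortcuts are Ladders}\label{sec:ladders}

We want to apply Proposition \ref{prop:hulls} when $x$ and $y$ are the images of two adjacent sides of a relator $r$. The difficulty is that the geometry of $X$ depends on the same relators. We deal first with the relators other than $r$, and then with $r$ itself.

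\subsection{Decoupling}
A \emph{$K$-test} $\mathcal A$ assigns, to each list $J$ of at most $K$ words, a set $\mathcal A(J)$ of cyclically reduced words of length $\ell$. For any list $J'$, let $\mathcal A[J']$ be the union of the $\mathcal A(J)$ over its sublists $J$ of size at most $K$. The \emph{density} of a set of cyclically reduced words is its probability under the uniform measure.

\begin{lemma}\label{lem:decouple}
For all $K$ and $\eps>0$ there is $\eta>0$ with the following property. Fix, independently of $R$, a family of at most $e^M$ $K$-tests. Then w.o.p., for each test in the family for which $\mathcal A[R]$ has density at most $\eta$, at most $\eps M$ entries $r$ of $R$ belong to $\mathcal A[R\setminus r]$.
\end{lemma}

\begin{proof}
Suppose that a test violates the conclusion. Split the indices at random into two classes. An offending entry lies in the first class, while a list $J$ witnessing the offence lies in the second, with probability at least $2^{-K-1}$. So there are disjoint sets of indices, giving sublists $R_1$ and $R_2$, such that $|R_1|\geq2^{-K-1}\eps M$, all entries of $R_1$ lie in $\mathcal A[R_2]$, and $\mathcal A[R_2]$ has density at most $\eta$.

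For a fixed test and fixed index sets, this has probability at most $\eta^{2^{-K-1}\eps M}$, as one sees by conditioning on $R_2$. There are at most $e^M3^M$ choices, so it suffices to take $\eta$ small.
\end{proof}

\subsection{Buried Relators}
A given word $W$ of length $\ell/2$ is half of about $q^{\ell/2}$ possible relators, and each of these would provide an equally short alternative to $W$. We show that far fewer words could do so in cooperation with other relators.

\begin{defn}\label{def:buried}
Let $W$ be a word and $J$ a list of relators. A cyclically reduced word $r$ of length $\ell$, regarded as an additional relator, is \emph{$K$-buried over $(W,J)$} if there is a van Kampen diagram $D$ as follows. It is homeomorphic to a disc and has at most $K$ faces, each labelled by $r$ or by an entry of $J$. Its boundary consists of an arc labelled $W$, also called $W$, and a complementary arc $W'$. Moreover:
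\begin{enumerate}[label=(B\arabic*)]
\item the two sides of an interior edge never carry the same position of the same relator, and every embedded cycle of $D$ has length at least $\kappa\ell$;
\item $|W'|\leq|W|$, and some face is labelled by an entry of $J$;
\item if $W_0\neq W$ is an embedded path in $D$ joining the ends of $W$, and no $r$-face lies between $W$ and $W_0$, then $|W_0|\geq|W'|+\kappa\ell/2$.
\end{enumerate}
\end{defn}

Taking $W_0=W'$ in (B3) shows that $D$ has an $r$-face. An \emph{arc} of $D$ will mean a maximal path whose interior vertices have degree two and are not ends of $W$. By Euler's formula, $D$ has at most $3K+2$ arcs.

\begin{lemma}\label{lem:buried}
For each $K$ there is $\zeta>0$ such that w.o.p., for every word $W$, at most $q^{(1/2-\zeta)\ell}$ words are $K$-buried over $(W,R)$.
\end{lemma}

\begin{proof}
Let $\eps=\kappa/(10K)$ and $\zeta=\eps/2$. Let $R'$ be an independent list at density $\frac12+\eps$; it is used only for counting. Suppose that $R$ violates the conclusion for a word $W$. Conditionally on $R$, with probability tending to $1$, at least $q^{\eps\ell/3}$ entries of $R'$ are buried over $(W,R)$. It therefore suffices to show that this is incompatible with the conclusion of Lemma \ref{lem:pattern} for $R$, $R'$, $\eps$ and complexity $3K+2$. Let $N$ be the constant of that lemma.

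The \emph{shape} of a diagram records the planar complex, the ends of $W$, the base point and orientation of each face, which faces carry the same relator, and which carry $r$. There are $\ell^{O_K(1)}$ shapes, so exponentially many of our diagrams have the same shape $D$. Regard each as an assignment of entries of $R$ and $R'$ to at most $K$ slots.

By the sunflower lemma \cite{ER}, there are $K^2N$ of these assignments such that each slot has either the same entry in all of them, or pairwise different entries. Call the slot and its faces \emph{old} in the first case and \emph{new} in the second. The $r$-faces are new. An entry occurs in a new slot of at most $K$ of the assignments. So we can keep $N$ assignments which use pairwise disjoint sets of entries in the new slots.

Two faces are adjacent if they share an edge. Let $D'$ be any non-empty union of adjacency components of the new faces. Let $k$ be the number of faces of $D'$ not labelled $r$. Among the edges with exactly one side in $D'$, let $\mathrm{fr}$ be the number on $W'$, and let $\mathrm{pr}$ be the number of the others. The latter lie on $W$ or on old faces, so their labels are the same in all $N$ assignments.

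The interior arcs of $D'$ and these prescribed arcs define a pattern with $N$ disjoint solutions. Order its slots by decreasing multiplicity $m_i$ in $D'$. By (B1), each interior edge of $D'$ has a forced position on one of its sides, and so does each prescribed edge. The number of these edges is $\frac12(\ell|D'|+\mathrm{pr}-\mathrm{fr})$. By Lemma \ref{lem:pattern},
\[
\tfrac12(\ell|D'|+\mathrm{pr}-\mathrm{fr})\leq\sum m_ib_i\leq d\ell k+(\tfrac12+\eps)\ell(|D'|-k)+\eps\ell K .
\]
Hence
\begin{equation}\label{eq:prfr}
\mathrm{pr}-\mathrm{fr}+2\kappa\ell k\leq4K\eps\ell<\kappa\ell/2 .
\end{equation}
We now choose $D'$ so as to violate this.

\noindent\textsc{Case} 1. Some component of the new faces has no edge on $W'$. Let $D'$ be this component. Its boundary contains an embedded cycle, so $\mathrm{fr}=0$ and $\mathrm{pr}\geq\kappa\ell$. This contradicts \eqref{eq:prfr}.

\noindent\textsc{Case} 2. Every component has an edge on $W'$. Let $D'$ consist of all new faces. Complete $D$ to a sphere by adding an auxiliary edge between the ends of $W$, an old region along $W$, and a new region along $W'$. The new regions form a connected set. The number of edges of $D$ separating an old region from a new one is
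\[
\mathrm{cut}=\mathrm{pr}+|W'|-\mathrm{fr}.
\]
Let $O$ be the component of the old regions which contains the added old region. Both $O$ and its complement are connected. So the edges between them form an embedded cycle, consisting of the auxiliary edge and a path $W_0$. We have $\mathrm{cut}\geq|W_0|$, and no $r$-face lies between $W$ and $W_0$.

If $W_0\neq W$, then (B3) gives $\mathrm{pr}-\mathrm{fr}\geq\kappa\ell/2$. If $W_0=W$, then $O$ contains no face of $D$, and (B2) gives $\mathrm{pr}-\mathrm{fr}\geq0$ together with a face not labelled $r$. If this face is new, then $k\geq1$. If it is old, then the boundary of its component contributes at least $\kappa\ell$ further edges to the cut, so $\mathrm{pr}-\mathrm{fr}\geq\kappa\ell$. Each possibility contradicts \eqref{eq:prfr}.
\end{proof}

\subsection{Geodesics at a Corner}
Write every cyclically reduced word of length $\ell$ as $r=u_1u_2u_3u_4$. The \emph{sides} $u_j$, indexed modulo $4$, have fixed lengths in $\{\lfloor\ell/4\rfloor,\lceil\ell/4\rceil\}$. Let $\W$ be the set of reduced words of these lengths. \emph{Corner $j$} of $r$ is the point between $u_{j-1}$ and $u_j$, and the \emph{half} $U_j$ is $u_{j-1}u_j$.

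Given $\gamma>0$, put $k=\lfloor\gamma\ell\rfloor$, and let $U_j^\circ$ be $U_j$ with $k$ letters removed from each end. We use the same names for the corresponding vertices and paths on a $2$-cell labelled $r$.

\begin{prop}\label{prop:corner}
Let $C,\eps>0$ and $0<\gamma\leq\kappa/100$. W.o.p., for every map $x$ from $\W$ to the ball of radius $C\ell$ about $1$, there are subgraphs $Y(u)\ni x(u)$, each with at most $\ell^2$ vertices, and a set $Z$ of at most $\ell^4$ vertices, with the following property. For each $j$, all but at most $\eps M$ entries $r$ of $R$ satisfy the statements below, where $u=u_{j-1}^{-1}$, $v=u_j$ and $\Delta=Y(u)\cup Y(v)$.
\begin{enumerate}[label=(\alph*)]
\item Every common vertex of $Y(u)$ and $Y(v)$ lies in $Z$.
\item If a path in $\Delta$ is labelled by the $2k$ letters of $r$ centred at corner $j$, then its midpoint is within distance $k$ of $Z$.
\item No word of length $k$ occurs twice in the cyclic words $r^{\pm1}$.
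\item Let $P$ be a geodesic from $x(u)$ to $x(v)$. Each edge of $P$ outside $\Delta$ lies in a subpath of $P$ which, after removing at most $2k$ edges from each end, is the path $U_{j+2}^\circ$ on a $2$-cell labelled $r$. The path $U_j^\circ$ on this $2$-cell lies in $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $K=\lceil6C/\kappa\rceil$, $K_1=3K+2$ and $t=\lfloor k/(8K_1)\rfloor$. Take $\eta$ from Lemma \ref{lem:decouple} for $K$ and $\eps$. Let $\sigma=\frac12(\sigma_{\lfloor\ell/4\rfloor}+\sigma_{\lceil\ell/4\rceil})$. Apply Proposition \ref{prop:hulls}, with $\eta/16$, to the image of $\sigma$ under $x$. Let $Y(u)$ be the hull of $x(u)$, and put
\[
Z=\big\{z:\ \sigma\{u:z\in Y(u)\}\geq\ell^{-2}\big\}.
\]
Each hull has at most $C'\ell+1$ vertices, so the size bounds hold. Note that $K$ does not depend on $C'$. Fix $j$.

\textbf{Step 1.} \emph{Defining a test.}

Let $\mathcal A(J)$ be the set of cyclically reduced words $r$ of length $\ell$ for which at least one of the following holds.
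\begin{enumerate}[label=(T\arabic*)]
\item $Y(u)$ and $Y(v)$ have a common vertex outside $Z$.
\item Some subword of length $t$ of $u$ labels a path in $Y(v)$, or one of $v$ labels a path in $Y(u)$, or one of $U_{j+2}$ labels a path in $\Delta$.
\item Some word of length $t$ occurs twice in the cyclic words $r^{\pm1}$.
\item There are a path in $\Delta$, from $p$ to $p'$ say, and a reduced word $W_0$ equal to its label in $\langle S\mid J\rangle$, such that $|W_0|<|p,p'|_\Delta+\kappa\ell/2$ and $W_0$ labels no path in $\Delta$ starting at $p$.
\item $r$ is $K$-buried over $(W,J)$ for the label $W$ of some reduced path in $\Delta$.
\end{enumerate}
This definition does not refer to $X$. It uses only the abstract labelled graph $\bigcup_uY(u)$, its subgraphs $Y(u)$, and its subset $Z$. The number of possibilities for these data, over all $R$ and $x$, is $\exp(O(|\W|\ell^3))$. Since $d>1/4$, this is at most $e^M$. So Lemma \ref{lem:decouple} applies to the family of all such tests.

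\textbf{Step 2.} \emph{The set $\mathcal A[R]$ has density at most $\eta$.}

For a random cyclically reduced word, the law of $(u,v)$ is at most $8\,\sigma\times\sigma$. The law of $(u,v,U_{j+2})$ is at most a constant times that of three independent uniform reduced words.

By the definition of $Z$, condition (T1) has probability at most $8(C'\ell+1)\ell^{-2}$. Short reduced paths are determined by their endpoints, so $\Delta$ contains only $\ell^{O_K(1)}$ reduced paths of length at most $K\ell$. Hence (T2) has exponentially small probability. So does (T3), by \eqref{eq:pattern}, since a repeated word of length $t$ forces at least $t/2$ positions.

Condition (T4), with $J$ a sublist of $R$, fails whenever $\Delta$ is strongly convex. So it has probability at most $\eta/2$. Finally, by Lemma \ref{lem:buried}, each of the $O(q^{\ell/2})$ pairs $(u,v)$ gives at most $\ell^{O_K(1)}q^{(1/2-\zeta)\ell}$ words satisfying (T5). So (T5) also has exponentially small probability.

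By Lemma \ref{lem:decouple}, all but $\eps M$ entries $r$ of $R$ lie outside $\mathcal A[R\setminus r]$. Fix such an entry. Statements (a) and (c) are immediate. For (b), the failure of (T2) shows that the path has an edge in $Y(u)$ and an edge in $Y(v)$. So it has a vertex in both, and this vertex lies in $Z$. It remains to prove (d).

\textbf{Step 3.} \emph{Shortcuts use only $r$-faces.}

An edge of $P$ outside $\Delta$ lies in a subpath $W'$ which meets $\Delta$ exactly in its endpoints $p,p'$. These are within $2C\ell$ of $1$. The hulls are strongly convex and contain $1$, so $|p,p'|_\Delta\leq4C\ell$, while $|W'|\leq2C\ell$.

Among all paths $W$ in $\Delta$ from $p$ to $p'$ and all van Kampen diagrams $D$ between $W$ and $W'$, minimize first $|D|$ and then $|W|$. Then $D$ and $W$ are reduced, and $|D|\leq K$ by Theorem \ref{thm:IPI}. The path $W$ is embedded in $D$, since a closed subpath could be removed together with the subdiagram it bounds. The geodesic $W'$ is embedded and meets $W$ only at its ends. So $D$ is homeomorphic to a disc. It satisfies (B1), and $|W'|\leq|W|$.

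It also satisfies (B3). Otherwise there is a path $W_0$ as in (B3) with
\[
|W_0|<|W'|+\kappa\ell/2\leq|p,p'|_\Delta+\kappa\ell/2 .
\]
Its label equals that of $W$ modulo at most $K$ entries of $R\setminus r$. As (T4) fails, the free reduction of $W_0$ is a path in $\Delta$ from $p$ to $p'$. The part of $D$ between $W_0$ and $W'$ has fewer faces than $D$, contrary to minimality.

Since (T5) fails, (B2) must fail. Thus every face of $D$ is labelled $r$.

\textbf{Step 4.} \emph{The diagram $D$ is a ladder.}

There are at most $K_1$ arcs in $D$, and interior arcs are shorter than $t$ because (T3) fails. Consider a face of $D$. At most $2K_1t$ of its letters lie on interior arcs. Because (T2) fails, at most $2K_1t$ letters of its half $U_{j+2}$ lie on $W$. So all but $4K_1t$ letters of $U_{j+2}$ lie on $W'$. As $W'$ is geodesic, at most $\ell/2$ letters of the face lie on $W'$. It follows that at most $4K_1t+2$ letters of $U_j$ lie on $W'$, and that all but $6K_1t+2\leq k$ letters of $U_j$ lie on $W$.

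In particular every face has edges on both $W$ and $W'$. By planarity, the edges of a face on $W$ then form a single path, and so do its edges on $W'$. Indeed, a face trapped between two such paths could not reach the opposite side. By the counts above, the first path contains $U_j^\circ$. The second contains $U_{j+2}^\circ$ and exceeds it by at most $2k$ edges at each end. This proves (d).
\end{proof}

\section{Rigidity of Cocycles and Couplings}\label{sec:rigidity}

A cocycle $f$ defines two unitary representations of $G$ on $L^2(\Omega;\ell^2(G))$:
\[
(\pi_0(g)\xi)(\omega)=f_\omega(g)\cdot\xi(g^{-1}\omega),\qquad
(\pi_1(g)\xi)(\omega)=f_\omega(g)\cdot\xi(g^{-1}\omega)\cdot g^{-1}.
\]
Here the dots denote left and right translation on $\ell^2(G)$. Cohomologous cocycles give equivalent representations.

\begin{prop}\label{prop:vector}
W.o.p., for every cocycle over a p.m.p.\ action of $G$, one of $\pi_0,\pi_1$ has a non-zero invariant vector.
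\end{prop}

\begin{proof}
Let $\eps=1/20$ and $\gamma=\min\{\alpha/2,\kappa/100\}$. Take $C$ from Proposition \ref{prop:short}, and assume the conclusion of Proposition \ref{prop:corner} for $C,\eps,\gamma$.

Suppose that neither representation has an invariant vector. The same is then true over almost every ergodic component, so we may assume that the action is ergodic. We may also assume that $f$ is as in Proposition \ref{prop:short}. If $\xi\in V_-$, then $|\xi|$ is invariant. So $V_\pm=0$, and Proposition \ref{prop:gap} gives
\begin{equation}\label{eq:gap}
\|\pi_i(\sigma_t)\|\leq q^{-\alpha\ell}\qquad(i=0,1,\quad t\geq\ell/5).
\end{equation}

For each $\omega$, put $x(u)=f_\omega(u)$ if $|1,f_\omega(u)|\leq C\ell$, and $x(u)=1$ otherwise. Let $Y_\omega(u)$ and $Z_\omega$ be given by Proposition \ref{prop:corner}. There are finitely many maps $x$, so these can be chosen measurably. Define
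\[
Y(g,gu)=f_\omega(g)Y_{g^{-1}\omega}(u),\qquad Z(g)=f_\omega(g)Z_{g^{-1}\omega},
\]
and let $Z^+(g)$ be the $k$-neighbourhood of $Z(g)$.

Choose $\omega$ and an entry $r=u_1u_2u_3u_4$ of $R$ independently at random. Let $g_1=1$, $g_2=u_1$, $g_3=u_1u_2$ and $g_4=u_1u_2u_3$. For each $j$, the point $g_j^{-1}\omega$ has the law of $\omega$ and is independent of $r$. By the bound on marginals in Lemma \ref{lem:mixing}, each side has an image longer than $C\ell$ with probability at most $2\eps$. So with probability at least $1-10\eps=1/2$, all four images are short, and $r$ satisfies (a)--(d) at corners $2$ and $4$, for the data attached to $g_2^{-1}\omega$ and $g_4^{-1}\omega$ respectively.

\begin{claim}
On this event, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $Z(g_4)$ meets $Y(g_2,g_1)$ or $Y(g_2,g_3)$.
\item $Z^+(g_2)g_2^{-1}$ meets $Z^+(g_4)g_4^{-1}$.
\end{enumerate}
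\end{claim}

\begin{proof}
For $j=2,4$ let $\Delta_j=Y(g_j,g_1)\cup Y(g_j,g_3)$. Let $P$ be a geodesic from $f_\omega(g_1)$ to $f_\omega(g_3)$.

Suppose first that $P$ lies in both $\Delta_2$ and $\Delta_4$. It begins in $Y(g_4,g_1)$ and ends in $Y(g_4,g_3)$, so by (a) it meets $Z(g_4)$. This gives (i).

Otherwise, since (ii) is symmetric, we may assume that $P\not\subset\Delta_2$. By (d), there is a $2$-cell $\Pi$ labelled $r$ whose path $U_2^\circ$ lies in $\Delta_2$ and whose path $U_4^\circ$ lies on $P$. Its corners are $hg_1,\dots,hg_4$ for some $h\in G$. By (b), $hg_2\in Z^+(g_2)$.

Consider the $2k$ edges of $P$ centred at $hg_4$. Suppose one of them lies outside $\Delta_4$. By (d) at corner $4$, a subpath of $P$ labelled $(U_2^\circ)^{\pm1}$ then comes within $3k$ of $hg_4$. It overlaps the path $U_4^\circ$ of $\Pi$ in at least $\ell/4-4k-1\geq k$ edges, which contradicts (c). So these $2k$ edges lie in $\Delta_4$, and (b) gives $hg_4\in Z^+(g_4)$. Thus $h$ lies in both sets in (ii).
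\end{proof}

We finish by showing that both alternatives have probability $o(1)$. Write $g_4=u$ and $g_2=v$, so that $(u,v)$ has the law $\nu$ of Lemma \ref{lem:mixing} at corner $1$, with lengths $a,b$.

Let $\xi(\omega)$ be the indicator function of $Z_\omega$, and let $F(v)(\omega)$ be that of the vertex set of $Y(v,1)$. These are non-negative vectors, of norms at most $\ell^2$ and $\ell$. Moreover $(\pi_0(u)\xi)(\omega)$ is the indicator of $Z(u)$. By Lemma \ref{lem:mixing} and \eqref{eq:gap}, the probability that $Z(g_4)$ meets $Y(g_2,g_1)$ is at most
\[
\E_\nu\langle\pi_0(u)\xi,F(v)\rangle\leq2\langle\pi_0(\sigma_a)\xi,\E_{\sigma_b}F\rangle+\lambda\ell^3\leq(2q^{-\alpha\ell}+\lambda)\ell^3 .
\]
The same argument at corner $3$, with $g_3^{-1}\omega$ in place of $\omega$, bounds the other half of (i).

Now let $\xi^+(\omega)$ be the indicator of $Z^+(1)$, so that $\|\xi^+\|^2\leq2\ell^4q^{\gamma\ell}$. Then $(\pi_1(g)\xi^+)(\omega)$ is the indicator of $Z^+(g)g^{-1}$. So (ii) has probability at most
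\[
\E_\nu\langle\pi_1(u)\xi^+,\pi_1(v)\xi^+\rangle\leq\big(\|\pi_1(\sigma_{a+b})\|+\lambda\big)\|\xi^+\|^2\leq2(q^{-\alpha\ell}+\lambda)\ell^4q^{\gamma\ell}.
\]
These bounds do not depend on the cocycle and tend to $0$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
By exhaustion, it suffices to bring $f$ to one of the two required forms on an invariant set of positive measure. Let $\xi$ be an invariant vector given by Proposition \ref{prop:vector}, and restrict to the invariant set where $\xi(\omega)\neq0$. Let $A_\omega\subset G$ be the non-empty finite set on which $|\xi(\omega)|$ is largest.

If $\xi$ is $\pi_0$-invariant, then $A_\omega=f_\omega(g)A_{g^{-1}\omega}$. As $G$ is torsion-free, it acts freely on its non-empty finite subsets. Fix a representative of each orbit, and let $\varphi(\omega)$ be the element carrying the representative to $A_\omega$. Then $\varphi(\omega)=f_\omega(g)\varphi(g^{-1}\omega)$, so \eqref{eq:cohom} gives $f'_\omega(g)=1$.

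If $\xi$ is $\pi_1$-invariant, then $A_\omega=f_\omega(g)A_{g^{-1}\omega}g^{-1}$. So the law of the finite set $A_\omega^{-1}A_\omega$ is invariant under conjugation. All non-trivial conjugacy classes are infinite, so this set is almost surely $\{1\}$. Thus $A_\omega$ is a single point $\varphi(\omega)$, and \eqref{eq:cohom} gives $f'_\omega(g)=g$.
\end{proof}

The next deduction is standard \cite{Fur1,MS,Kid,BFS}. We include it for completeness.

\begin{proof}[Proof of Theorem \ref{thm:ME}]
First let $\Sigma$ be a coupling of $G$ with itself, and let $\Omega$ be a fundamental domain for the second factor. There are an action of $G$ on $\Omega$ and a cocycle $c$, defined by $(g,c(g,\omega))\omega=g\cdot\omega\in\Omega$. Apply Theorem \ref{thm:cocycle}, and replace each $\omega$ by $(1,\varphi(\omega)^{-1})\omega$.

The part $\Omega_0$ becomes a set of finite measure invariant under the first factor. That factor is infinite and has a fundamental domain, so $\Omega_0$ is null. Hence the new fundamental domain is invariant under the diagonal subgroup. Setting $F((1,g)\omega)=g^{-1}$ for $\omega$ in it, we obtain a map $F\colon\Sigma\to G$ with $F((g,g')s)=gF(s)g'^{-1}$.

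Now let $\Sigma$ be a coupling of $G$ with $H$. The quotient of $\Sigma\times\Sigma$ by the diagonal action of $H$ is a coupling of $G$ with itself. So there is an $H$-invariant map $F\colon\Sigma\times\Sigma\to G$ with $F(gs,g's')=gF(s,s')g'^{-1}$. The expression
\[
F(s_1,s_2)F(s_3,s_2)^{-1}F(s_1,s_3)^{-1}
\]
is invariant under $H$, and under the copies of $G$ acting on $s_2$ and $s_3$. The quotient of $\Sigma^3$ by these three actions has finite measure. The remaining copy of $G$ preserves this measure and conjugates the expression, which is therefore $1$ almost everywhere.

Fix a generic $s_2$ and put $\Psi(s)=F(s,s_2)$. Then $\Psi(gs)=g\Psi(s)$ and $F(s,s')=\Psi(s)\Psi(s')^{-1}$. By the $H$-invariance of $F$, the element $\rho(h)=\Psi(hs)^{-1}\Psi(s)$ is almost everywhere independent of $s$. So $\rho\colon H\to G$ is a homomorphism, and
\[
\Psi((g,h)s)=g\Psi(s)\rho(h)^{-1}.
\]
The set $\Psi^{-1}(1)$ is a fundamental domain for $G$, so it has finite positive measure. It is invariant under $\ker\rho$, which is therefore finite. The sets $\Psi^{-1}(g\rho(H))$ partition the finite measure space $\Sigma/H$ into $[G:\rho(H)]$ parts of equal measure. So this index is finite.
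\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) A stable orbit equivalence between free ergodic actions of $G$ on $\Omega$ and of $H$ on $\Omega'$ gives a coupling $\Sigma$ with $\Sigma/H\cong\Omega$ and $\Sigma/G\cong\Omega'$. For an orbit equivalence, the two quotients have equal measure \cite{Fur2}. Take $\Psi$ and $\rho$ as above. Then $\Omega'\cong\Psi^{-1}(1)$, with $h$ acting as $(\rho(h),h)$. The partition at the end of the last proof shows that the action of $G$ on $\Omega$ is induced from that of $\rho(H)$ on $\Omega'/\ker\rho$. This is a virtual conjugacy.

(2) By Popa-Vaes \cite{PV}, the crossed product of any free ergodic p.m.p.\ action of a non-elementary hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. So the two actions are orbit equivalent. Comparing measures in (1) gives $|\ker\rho|=[G:\rho(H)]$. Weak mixing makes $\rho(H)$ ergodic on $\Omega$, so this index is $1$. Thus $\rho$ is an isomorphism and the actions are conjugate.

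(3) The group $G'$ at density $d'$ is torsion-free. If it were measure equivalent to $G$, it would embed in $G$ with finite index. Both presentations are aspherical, so this would give
\[
1-n+\lfloor q^{d'\ell}\rfloor=\chi(G')\geq\chi(G)=1-n+M,
\]
which is false for large $\ell$.
\end{proof}

Finally, we return to walls to show that the density bound in Theorem \ref{thm:cocycle} cannot be lowered.

\begin{prop}\label{prop:sharp}
At every density $0<d<1/4$, the conclusion of Theorem \ref{thm:cocycle} fails w.o.p.
\end{prop}

\begin{proof}
By \cite[Theorem A]{Ash}, $G$ acts on a CAT(0) cube complex so that a vertex $o$ has unbounded orbit. Consider the countably many half-spaces which separate this orbit. Let $\Omega$ be the space of assignments $\omega$ of signs $\pm1$ to them, with complementary half-spaces receiving opposite signs. Give $\Omega$ the uniform product measure.

Let $b_\omega(g)$ be the sum of the signs of the half-spaces containing $go$ but not $o$. Then $b_\omega(gh)=b_\omega(g)+b_{g^{-1}\omega}(h)$. Choose $s\neq1$ in $G$, and consider the cocycle $f_\omega(g)=s^{b_\omega(g)}$.

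Suppose that $f_\omega(g)=\varphi(\omega)g\varphi(g^{-1}\omega)^{-1}$ on an invariant set of positive measure. Then $\omega\mapsto\varphi(\omega)^{-1}\langle s\rangle$ is equivariant there. It gives a non-zero finite invariant measure on the infinite set $G/\langle s\rangle$, which is impossible.

Suppose instead that $f_\omega(g)=\varphi(\omega)\varphi(g^{-1}\omega)^{-1}$ almost everywhere. Then a single finite set contains $b_\omega(g)$ with probability at least $1/2$, for every $g$. This is also impossible, since $b_\omega(g)$ is a sum of independent signs whose number is unbounded in $g$.
\end{proof}

\end{document}
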